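\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sym}{\mathbf{S}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rankpsd}{rank_{psd}}
\let\Re\relax
\DeclareMathOperator{\Re}{Re}
\let\Im\relax
\DeclareMathOperator{\Im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title{Sublogarithmic semidefinite lifts of regular polygons}
\author{Claude}
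\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The positive semidefinite (psd) rank of a polytope is the least $d$ for which the polytope is a linear image of an affine slice of the cone of $d\times d$ psd matrices. For the regular $N$-gon this number was known to lie between $\sqrt{\log_2 N}$ and $O(\log N)$, and it was conjectured to equal $1+\lceil\log_2N\rceil$.

We show that the psd rank of the regular $N$-gon is $(\log N)^{1/2+o(1)}$. This disproves the conjecture. It also answers in the negative a question of Fawzi and Safey El Din, who asked whether the psd rank of every polytope is at least logarithmic in its number of vertices. Our construction compresses a certificate that has one term per dyadic scale, using lacunary Fourier series and a graph of Ruzsa--Szemer\'edi type. We also sharpen the bounds of Fawzi, Saunderson and Parrilo for lifts that respect the symmetry of the polygon. The smallest equivariant Hermitian lift has size exactly $1+\lceil\log_2N\rceil$, and the smallest equivariant real lift has size $(2+o(1))\log_3N$.
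\end{abstract}

\section{Introduction}

\subsection{Preliminaries}

Write $\Sym^d_+$ and $\HH^d_+$ for the cones of real symmetric and of Hermitian psd matrices of order $d$.

\begin{defn}[\cite{GPT}]
A \emph{psd lift of size $d$} of a polytope $P$ is a representation $P=\pi(\Sym^d_+\cap\cL)$ with $\cL$ an affine subspace and $\pi$ a linear map. The least possible $d$ is the \emph{psd rank} $\rankpsd(P)$. Using $\HH^d_+$ or $\RR^d_+$ in place of $\Sym^d_+$ gives \emph{Hermitian lifts} and \emph{LP lifts}.
\end{defn}

Let $P_N$, $N\ge3$, be the regular $N$-gon. Its smallest LP lift has size $\Theta(\log N)$: the upper bound is due to Ben-Tal and Nemirovski \cite{BTN} (see \cite{FRT} for general $N$) and the lower bound to Goemans \cite{Goemans}. For psd lifts the best general lower bound is that of Fawzi and Safey El Din \cite[Theorems 1 and 4]{FS}:
\begin{equation}\label{eq:FS}
\rankpsd(P)\ge\sqrt{\log_2 N}\qquad\text{for every polytope $P$ with $N$ vertices.}
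\end{equation}
They asked whether the square root can be removed. On numerical evidence, Vandaele, Glineur and Gillis \cite[Conjecture 1]{VGG} conjectured that $\rankpsd(P_N)=1+\lceil\log_2N\rceil$; see also \cite{GGS}.\footnote{The discussion in \cite[Section 5.1]{VGG} displays a lower bound of order $\log N/\log\log N$. The bound obtained from quantifier elimination is the square root of this quantity, as stated in \cite{FSP,FS}.} Recently Bhardwaj \cite{Bh} proved that the order $\log N$ is correct for lifts whose vertex factors have bounded rank. To our knowledge no lift of $P_N$ of size $o(\log N)$ was known.

\paragraph{Equivariant lifts} Suppose a group acts linearly and preserves $P$. A lift is \emph{equivariant} if there is a $d$-dimensional representation $\varrho$ of the group such that each map $Y\mapsto\varrho(g)Y\varrho(g)^*$ preserves $\cL$, and $\pi(\varrho(g)Y\varrho(g)^*)=g\pi(Y)$ for all psd $Y\in\cL$. For real lifts $\varrho$ is required to be real.

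Our starting point is the work of Fawzi, Saunderson and Parrilo \cite{FSP}. They gave an equivariant psd lift of $P_{2^n}$ of size $2n-1$, and proved that rotation-equivariant lifts of $P_N$, even Hermitian ones, have size at least $\ln(N/2)$. In \cite{FSP2} they obtained equivariant lifts of size $O(\log N)$ for all $N$. The following problem was left open in \cite{FSP}.

\begin{question}\label{q:main}
How much smaller can a psd lift of $P_N$ be if it need not be equivariant?
\end{question}

\subsection{Summary of contributions}

\begin{enumerate}
\item We construct psd lifts of $P_N$ of size $(\log N)^{1/2+o(1)}$, for all $N$. This matches \eqref{eq:FS} up to the $o(1)$ in the exponent. The conjecture of \cite{VGG} therefore fails for all large $N$, and the exponent $1/2$ in \eqref{eq:FS} cannot be increased, even in the plane.
\item We determine the size of the smallest equivariant lift of $P_N$, exactly in the Hermitian case and asymptotically in the real case. With the first result, this shows that the saving in Question~\ref{q:main} is nearly quadratic.
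\end{enumerate}
Table~\ref{tbl} compares these results with the earlier bounds.

\begin{table}[ht]
\centering
\begin{tabular}{llll}
\toprule
Type of psd lift & Earlier lower bound & Earlier upper bound & This paper\\
\midrule
Unrestricted & $\sqrt{\log_2N}$ \cite{FS} & $O(\log N)$ \cite{BTN,FRT} & $(\log N)^{1/2+o(1)}$\\
Equivariant, Hermitian & $\ln(N/2)$ \cite{FSP} & $O(\log N)$ \cite{FSP2} & $1+\lceil\log_2N\rceil$\\
Equivariant, real & $\ln(N/2)$ \cite{FSP} & $2n-1$ for $N=2^n$ \cite{FSP} & $(2+o(1))\log_3N$\\
\bottomrule
\end{tabular}
\caption{Size of the smallest psd lift of the regular $N$-gon.}
\label{tbl}
\end{table}

\subsection{Notation and statement of results}

As in \cite{FSP}, the vertices of $P_N$ are the points $(\cos\theta,\sin\theta)$ with $\theta$ an odd multiple of $\pi/N$. All constants in $O(\cdot)$ are absolute. Our main result is the following.

\begin{thm}\label{thm:main}
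There is a constant $C$ such that for all $N\ge3$,
\[
\sqrt{\log_2N}\;\le\;\rankpsd(P_N)\;\le\;\sqrt{\log_2N}\,\exp\Bigl(C\sqrt{\log_2\log_2N}\Bigr).
\]
\end{thm}

The left inequality is \eqref{eq:FS}, and we prove the right one. The proof has three steps. First we write the slack of a facet as a sum of about $\log_2 N$ terms, one for each dyadic scale, keeping a small reserve of squares at every scale. Next we merge all scales in a residue class modulo $r=O(\log\log N)$ into a single term of psd rank at most three. Merging creates errors, which must be cancelled exactly. The errors are small and can be grouped into $O(\log N)$ products of a simple form. In the last step the reserve absorbs all these products at once, through the entries of matrices of order $(\log N)^{1/2+o(1)}$.

For equivariant lifts we prove the following.

\begin{thm}\label{thm:equiv}
Let $N\ge3$.
\begin{itemize}
\item[(a)] The smallest rotation-equivariant Hermitian lift of $P_N$ has size $1+\lceil\log_2N\rceil$.
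\item[(b)] Every rotation-equivariant real psd lift of $P_N$ has size at least $2\log_3N$. There is a real psd lift, equivariant under the full dihedral group, of size $2\log_3N+O(\log N/\log\log N)$.
\end{itemize}
\end{thm}

For $N=2^n$, part (b) lowers the size $2n-1$ of \cite{FSP} to $(1.26\ldots+o(1))n$, and this constant is optimal.

\paragraph{Organization} Section~\ref{sec:cert} gives the certificate and Section~\ref{sec:absorb} the absorption argument. They are combined in Section~\ref{sec:construction} to prove Theorem~\ref{thm:main}. Section~\ref{sec:equiv}, which is independent of these, proves Theorem~\ref{thm:equiv}. We first recall how lifts are obtained from matrix factorizations.

\subsection{Psd lifts from factorizations}

Let $M(x,y)$ be a nonnegative matrix. We write $\rk M$ for the least $d$ such that $M(x,y)=\Tr(A(x)B(y))$ with $A(x),B(y)\in\HH^d_+$. By the factorization theorem \cite{GPT}, $\rankpsd(P)$ equals the corresponding quantity, with real factors, for the slack matrix $S$ of $P$. The usual real representation of complex matrices then gives
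\begin{equation}\label{eq:real}
\rankpsd(P)\le2\rk S.
\end{equation}
We use the following standard facts.
\begin{itemize}
\item $\rk(M+M')\le\rk M+\rk M'$, by taking direct sums of factors. Likewise $\rk$ is subadditive when a matrix is cut into blocks, and it does not increase on submatrices.
\item $\rk(MM')\le\rk M\cdot\rk M'$ for the entrywise product, by taking tensor products.
\item If $f(x,y)$ is a complex matrix, then $\rk|f|^2$ is at most the ordinary rank of $f$.
\item A nonnegative matrix of rank at most two has $\rk\le2$, since all its columns are nonnegative combinations of two of them.
\end{itemize}

\section{A certificate with a reserve at every scale}\label{sec:cert}

Put $\tau=\tan(\pi/(4N))$. Since $\tan(s)/s$ is increasing, $N\tau\le3\tan(\pi/12)<5/6$. Let $X$ be the set of $2N$-th roots of unity. For $x,y\in X$ set $z=x\bar y=e^{i\theta}$ and
\[
G(x,y)=\Re\bigl((1+i\tau)(1-z)\bigr)=1-\cos\theta+\tau\sin\theta .
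\]
Each row of the slack matrix of a polygon has two zeros, whereas $G$ vanishes only on the diagonal. This makes $G$ easier to work with, and the next lemma shows that it is enough to do so.

\begin{lem}\label{lem:reduce}
$\rankpsd(P_N)\le128\rk G$.
\end{lem}
\begin{proof}
Index the vertices by $k\in\{1,\dots,N\}$ and the facets by $l\in\{0,\dots,N-1\}$. Put $t=k-l$ and $\psi=\pi/(4N)$. The slack matrix is
\[
S(k,l)=\cos(\pi/N)-\cos((2t-1)\pi/N)=2\sin(4\psi t)\sin(4\psi(t-1)).
\]
Using $\sin4s=4\sin s\cos s\cos2s$, we see that $S$ is a positive multiple of the entrywise product of
\[
S'(k,l)=\sin(\psi t)\sin(\psi(t-1))
\]
with the four matrices $\cos(\psi t)$, $\cos(2\psi t)$, $\cos(\psi(t-1))$ and $\cos(2\psi(t-1))$. These four have rank at most two, and they are nonnegative because $|t|,|t-1|\le N$. Hence $\rk S\le16\rk S'$.

Cut $S'$ into four blocks according to the parities of $k$ and $l$. Let $\theta=2\psi t$ if $t$ is even and $\theta=2\psi(t-1)$ if $t$ is odd. In both cases $\theta\in(\pi/N)\ZZ$ and
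\[
S'=\sin(\theta/2)\sin(\theta/2\mp\psi)=\tfrac12\cos\psi\,(1-\cos\theta\mp\tau\sin\theta).
\]
So each block is a positive multiple of a submatrix of $G$ or of its transpose. Thus $\rk S'\le4\rk G$, and \eqref{eq:real} finishes the proof.
\end{proof}

We now decompose $G$ along the binary expansion of $N$. Let
\[
L=\lfloor\log_2N\rfloor,\qquad n_j=\lfloor N/2^{L-j}\rfloor,\qquad p_j=1-z^{n_j}\qquad(0\le j\le L).
\]
Then $n_0=1$, $n_L=N$, $2^j\le n_j<2^{j+1}$, and $n_{j+1}=2n_j+\epsilon_j$ with $\epsilon_j\in\{0,1\}$. The next proposition is a variant, valid for all $N$, of the frequency-doubling certificate of \cite{FSP}. The terms with coefficient $\delta$ form the reserve.

\begin{prop}\label{prop:cert}
There are a number $\delta\in[\frac1{48L},1]$ and complex numbers $w_j=\lambda_j+i\mu_j$ with
\begin{equation}\label{eq:weights}
\lambda_j\ge0,\qquad0\le\mu_j\le2^{-L-j},\qquad\rho_j:=\lambda_j+\mu_j\le2\cdot4^{-j}\qquad(0\le j\le L),
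\end{equation}
such that on $X\times X$
\begin{equation}\label{eq:cert}
G=\sum_{j=0}^{L-1}\bigl(A_j+B_j+\delta4^{-j}|p_j|^2\bigr),
\end{equation}
where
\begin{align*}
A_j&=\rho_{j+1}|p_j|^2+\Re(w_{j+1}p_j^2),\\
B_j&=\epsilon_j\Bigl[\rho_{j+1}\bigl(|p_j|^2/n_j+n_j|p_0|^2\bigr)+\Re\bigl(w_{j+1}p_0p_j(1+z^{n_j})\bigr)\Bigr].
\end{align*}
Moreover $A_j+B_j\ge0$ and $\rk(A_j+B_j)\le24$ for each $j$.
\end{prop}
\begin{proof}
Define $\delta$ by
\[
2\delta\sum_{j=0}^{L-1}4^{-j}n_j^2=1-\tau(N-1).
\]
The sum lies in $[L,4L]$ and the right side in $[1/6,1]$, so $\delta$ is in the stated range. Set $w_L=i\tau/N$, and for $j=L-1,\dots,0$ set
\[
w_j=2w_{j+1}+2\rho_{j+1}(1+\epsilon_j/n_j)+2\delta4^{-j},\qquad
\kappa_j=\epsilon_j(w_{j+1}+2n_j\rho_{j+1}).
\]
Then $\lambda_j\ge0$ and $\mu_j=2^{L-j}\tau/N\le2^{L-j}/N^2\le2^{-L-j}$. We have
\[
p_{j+1}=2p_j-p_j^2+\epsilon_j\bigl(p_0-p_0p_j(1+z^{n_j})\bigr),\qquad|p_j|^2=2\Re p_j,
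\]
and these two identities give
\[
\Re(w_{j+1}p_{j+1})+A_j+B_j+\delta4^{-j}|p_j|^2=\Re(w_jp_j)+\Re(\kappa_jp_0).
\]
Since $z^N=\pm1$, we have $\Re(w_Lp_L)=0$. Summing over $j$ shows that the right side of \eqref{eq:cert} equals $\Re(wp_0)$, where $w=w_0+\sum_j\kappa_j$.

We check that $w=1+i\tau$. First,
\[
\Im w=\frac\tau N\Bigl(2^L+\sum_j\epsilon_j2^{L-1-j}\Bigr)=\tau.
\]
Next, $\rho_j=(4+2\epsilon_j/n_j)\rho_{j+1}+2\delta4^{-j}$ and $\Re\kappa_j+\Im\kappa_j=\epsilon_j(1+2n_j)\rho_{j+1}$. Therefore
\begin{equation}\label{eq:potential}
\rho_jn_j^2+\Re\kappa_j+\Im\kappa_j=\rho_{j+1}n_{j+1}^2+2\delta4^{-j}n_j^2 .
\end{equation}
Summing gives $\Re w+\Im w=\tau N+1-\tau(N-1)=1+\tau$, so $w=1+i\tau$. This proves \eqref{eq:cert}. Dropping the nonnegative terms $\Re\kappa_j+\Im\kappa_j$ from \eqref{eq:potential} gives $\rho_jn_j^2\le1+\tau\le2$, which completes \eqref{eq:weights}.

For the last claim, let $\omega=|\omega|e^{i\chi}$ with $|\omega|\le\rho$. Then
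\[
\rho(|f|^2+|g|^2)+2\Re(\omega fg)=(\rho-|\omega|)(|f|^2+|g|^2)+|\omega|\,|\bar f+e^{i\chi}g|^2 .
\]
If $f$ and $g$ are matrices of rank at most two, this expression is nonnegative and has $\rk\le8$. Take $\omega=w_{j+1}$ and $\rho=\rho_{j+1}$. Then $2A_j$ is such an expression, with $f=g=p_j$. If $\epsilon_j=1$, then $2B_j$ is a sum of two of them, with $f=p_j/\sqrt{n_j}$ and with $g=\sqrt{n_j}\,p_0$ or $g=\sqrt{n_j}\,z^{n_j}p_0$.
\end{proof}

\section{Absorbing small errors}\label{sec:absorb}

In this section $X$ may be any finite set. For a function $f$ on $X$, with scalar or matrix values, let
\[
\Delta f(x,y)=f(x)-f(y).
\]

\begin{defn}
Let $\cF$ be a family of functions $X\to\CC$. An \emph{$\eta$-small term} over $\cF$ is a matrix of the form
\[
\Re\bigl(\alpha(x)\beta(y)\,\Delta f\,\Delta g\bigr),
\]
where each of $f,g$ is a member of $\cF$ or the complex conjugate of a member, and $\alpha,\beta:X\to\CC$ satisfy $\|\alpha\|_\infty\|\beta\|_\infty\le\eta$.
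\end{defn}

\begin{prop}\label{prop:absorb}
Let $q\ge2$ and $\delta>0$. Suppose $\cF$ has at most $q$ members and $R$ is a sum of at most $q$ terms that are $(\delta/q^2)$-small over $\cF$. Then $\delta\sum_{f\in\cF}|\Delta f|^2+R$ is nonnegative, and
\[
\rk\Bigl(\delta\sum_{f\in\cF}|\Delta f|^2+R\Bigr)\le\sqrt q\,e^{O(\sqrt{\log q})}.
\]
\end{prop}

Treating the terms one at a time would give size $O(q)$. We instead place them in the entries of four matrices, arranged so that the trace of the product has no cross terms. The arrangement is a four-cycle version of the Ruzsa--Szemer\'edi graph \cite{RS}, built from Behrend's sphere \cite{Behrend}. It is well known, as is the use of progression-free sets to extract independent products in the theory of matrix multiplication \cite{CW}. We include the proof.

\begin{lem}\label{lem:behrend}
For $q\ge2$ there are an integer $m\le\sqrt q\,e^{O(\sqrt{\log q})}$ and maps $s_1,s_2,s_3,s_4:[q]\to[m]$ such that
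\begin{equation}\label{eq:cycle}
s_2(i_1)=s_2(i_2),\quad s_3(i_2)=s_3(i_3),\quad s_4(i_3)=s_4(i_4),\quad s_1(i_4)=s_1(i_1)
\end{equation}
holds only when $i_1=i_2=i_3=i_4$.
\end{lem}
\begin{proof}
Let $D=1+\lceil\sqrt{\log q}\rceil$ and $h=\lceil(Dq)^{1/(2D-2)}\rceil$. Some sphere centered at the origin meets $[h]^D$ in a set $\Omega$ of at least $h^D/(Dh^2)$ points. So there are at least $h^{2D-2}/D\ge q$ pairs $(a,b)\in[h]^D\times\Omega$. Identify $[q]$ with $q$ of these pairs and let $s_k(a,b)=a+(k-1)b\in[4h]^D$. We may take
\[
m=(4h)^D\le8^D(Dq)^{\frac12+\frac1{2D-2}}=\sqrt q\,e^{O(\sqrt{\log q})}.
\]
If the pairs $i_k=(a_k,b_k)$ satisfy \eqref{eq:cycle}, then $b_1+b_2+b_3=3b_4$. These four vectors have the same length, so they are equal. Then \eqref{eq:cycle} shows that the $a_k$ are equal too.
\end{proof}

\begin{lem}\label{lem:pack}
Let $q,m$ be as in Lemma~\ref{lem:behrend}. Let $f_i,g_i,\alpha_i,\beta_i:X\to\CC$, $i\in[q]$, satisfy $\sum_i|\alpha_i|^2\le1$ and $\sum_i|\beta_i|^2\le1$ pointwise. Then
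\[
M(x,y)=\sum_{i=1}^q\Bigl(|\Delta f_i|^2+|\Delta g_i|^2+2\Re\bigl(\alpha_i(x)\beta_i(y)\Delta f_i\Delta g_i\bigr)\Bigr)
\]
is nonnegative and $\rk M\le4m$.
\end{lem}
\begin{proof}
Let $E_{k,l}$ be the $m\times m$ matrix units, and define the matrix-valued functions
\[
\Phi=\sum_if_iE_{s_1(i),s_2(i)},\quad U=\sum_i\alpha_iE_{s_2(i),s_3(i)},\quad
\Gamma=\sum_ig_iE_{s_3(i),s_4(i)},\quad V=\sum_i\beta_iE_{s_4(i),s_1(i)}.
\]
Applying Lemma~\ref{lem:behrend} with three equal indices shows that in each sum the $q$ positions are distinct. Hence $U$ and $V$ have Frobenius norm at most one, $\|\Delta\Phi\|_F^2=\sum_i|\Delta f_i|^2$, and $\|\Delta\Gamma\|_F^2=\sum_i|\Delta g_i|^2$. The same lemma gives
\[
\Tr\bigl(\Delta\Phi\,U(x)\,\Delta\Gamma\,V(y)\bigr)=\sum_i\alpha_i(x)\beta_i(y)\Delta f_i\Delta g_i .
\]
Put
\[
T=\begin{bmatrix}\Phi&0\\0&\Gamma^*\end{bmatrix},\qquad
W=\begin{bmatrix}I&U\\U^*&I\end{bmatrix}\succeq0,\qquad
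Z=\begin{bmatrix}I&V^*\\V&I\end{bmatrix}\succeq0 .
\]
Then $M(x,y)=\Tr\bigl(Z(y)\,\Delta T\,W(x)\,\Delta T^*\bigr)$. Since $\Delta T=\begin{bmatrix}I&-T(y)\end{bmatrix}\begin{bmatrix}T(x)\\I\end{bmatrix}$, this equals $\Tr(A(x)B(y))$ for the psd matrices of order $4m$
\[
A(x)=\begin{bmatrix}T(x)\\I\end{bmatrix}W(x)\begin{bmatrix}T(x)\\I\end{bmatrix}^*,\qquad
B(y)=\begin{bmatrix}I&-T(y)\end{bmatrix}^*Z(y)\begin{bmatrix}I&-T(y)\end{bmatrix}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:absorb}]
After rescaling, the $i$th term of $R$ can be written as
\[
\frac\delta{2q}\cdot2\Re\bigl(\alpha_i(x)\beta_i(y)\Delta f_i\Delta g_i\bigr)\qquad\text{with}\qquad\|\alpha_i\|_\infty,\|\beta_i\|_\infty\le q^{-1/2}.
\]
Attach to it the portion $\frac\delta{2q}(|\Delta f_i|^2+|\Delta g_i|^2)$ of $\delta\sum_{f\in\cF}|\Delta f|^2$. Each member of $\cF$ is used at most $2q$ times, so what remains is a nonnegative combination of the $|\Delta f|^2$, $f\in\cF$. This remainder contributes at most $q$ further summands of the form in Lemma~\ref{lem:pack}, with $g_i=\alpha_i=\beta_i=0$. Now apply that lemma with $2q$ in place of $q$.
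\end{proof}

\section{Construction}\label{sec:construction}

We return to the notation of Section~\ref{sec:cert}. Let $r\ge2$ be an integer, to be chosen at the end, and put
\[
\gamma=2^{-r/4},\qquad J=\{j:\ r\le j<L-r\}.
\]
The at most $2r$ scales outside $J$ are left as they are. Those in $J$ will be merged.

Define the following functions on $X$:
\[
u_j(x)=2^{-j}x^{n_j}\quad(0\le j<L),\qquad h_j=c_j2^{j/2}u_j\quad(j\in J),\qquad\text{where }c_j=(4^j\lambda_{j+1}/2)^{1/4}.
\]
By \eqref{eq:weights} we have $c_j\le1$, so $\|h_j\|_\infty\le2^{-j/2}$. Also
\begin{equation}\label{eq:pu}
p_j=-2^j\,\bar y^{\,n_j}\,\Delta u_j .
\end{equation}
In particular, the reserve in \eqref{eq:cert} is $\delta\sum_j|\Delta u_j|^2$.

For each residue $k$ modulo $r$, let $H_k$ be the sum of the $h_j$ with $j\in J$ and $j\equiv k$. For $j\in J$ with $j\equiv k$, split this lacunary sum as
\[
H_k=h_j^-+h_j+h_j^+,
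\]
where $h_j^-$ collects the indices below $j$ and $h_j^+$ those above $j$. Summing a geometric series with ratio $\gamma^2\le1/2$ gives
\begin{equation}\label{eq:tail}
\|h_j^+\|_\infty\le2\gamma^2\,2^{-j/2}.
\end{equation}
Finally, let
\[
v_j=\gamma^{-1}2^{-j/2}h_j^-\quad(j\in J),\qquad\cF=(u_j)_{0\le j<L}\cup(v_j)_{j\in J}.
\]
We call a matrix \emph{negligible} if it is a sum of $O(1)$ terms that are $O(\gamma)$-small over $\cF$. The implied constants do not depend on $N$, $r$ or $j$.

\subsection{The error terms}

We first show that each scale in $J$ contributes essentially a fourth power.

\begin{lem}\label{lem:single}
For $j\in J$, the matrices $A_j+B_j-|\Delta h_j|^4$ and $|\Delta v_j|^2$ are negligible.
\end{lem}
\begin{proof}
Since $|p_j|^2+\Re(p_j^2)=2(\Re p_j)^2=|p_j|^4/2$, the choice of $c_j$ gives
\[
A_j=|\Delta h_j|^4+\mu_{j+1}\bigl(|p_j|^2+\Re(ip_j^2)\bigr).
\]
By \eqref{eq:pu} the last expression is a sum of two $(4^j\mu_{j+1})$-small terms, and $4^j\mu_{j+1}\le2^{j-L}\le2^{-r}\le\gamma$.

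Substituting \eqref{eq:pu} in $B_j$ gives at most four terms. Their coefficients have modulus at most $4^j\rho_{j+1}/n_j$, $\rho_{j+1}n_j$, and (twice) $2^j|w_{j+1}|$. By \eqref{eq:weights} each of these is at most $2^{-j}\le2^{-r}\le\gamma$. This proves the first claim.

If $j-r\notin J$ then $v_j=0$. Otherwise $h_j^-=h_{j-r}^-+h_{j-r}$, which reads
\[
v_j=\gamma^2v_{j-r}+\gamma c_{j-r}u_{j-r}.
\]
Expanding $|\Delta v_j|^2$ then gives four $\gamma^2$-small terms.
\end{proof}

Next we replace the sum of the fourth powers in a residue class by the fourth power of their sum. A direct expansion would produce far too many cross terms. We group them by their second smallest index, which leaves a bounded number of terms per scale.

\begin{lem}\label{lem:merge}
There are negligible matrices $D_j$, $j\in J$, such that
\[
\sum_{k\bmod r}|\Delta H_k|^4=\sum_{j\in J}\bigl(|\Delta h_j|^4+D_j\bigr).
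\]
\end{lem}
\begin{proof}
For complex numbers $b,a$ let $Q(b;a)=|b|^4+4|b|^2\Re(\bar ba)$. This is the part of $|b+a|^4$ of degree at most one in $a,\bar a$. Write $a_j=\Delta h_j^-$, $t_j=\Delta h_j$, $b_j=\Delta h_j^+$, and define
\[
D_j=Q(b_j+t_j;a_j)-Q(b_j;a_j+t_j)-|t_j|^4 .
\]
If $j$ and $j+r$ are in $J$, then $a_{j+r}=a_j+t_j$ and $b_{j+r}+t_{j+r}=b_j$. So the sum of $|t_j|^4+D_j$ over a residue class $k$ telescopes. At the first index of the class $a_j=0$, and $Q(b_j+t_j;a_j)=|\Delta H_k|^4$. At the last index $b_j=0$, and $Q(b_j;a_j+t_j)=0$. This proves the identity.

It remains to show that $D_j$ is negligible. Dropping the subscript $j$ and expanding,
\begin{equation}\label{eq:D}
D=\Re\Bigl[\,2\,t^2\cdot\bar b^{\,2}+4\,t\bar t\cdot\bar b(b+t)+4\,at\cdot(\bar b+\bar t)^2+4\,a\bar t\cdot b(2\bar b+\bar t)\Bigr].
\end{equation}
In each of the four products, substitute $t=c_j2^{j/2}\Delta u_j$ and $a=\gamma2^{j/2}\Delta v_j$ to the left of the dot. That part becomes a constant times $\Delta f\,\Delta g$, with $f,g$ in $\cF$ up to conjugation. The constant is $O(2^j)$ in the first two products and $O(\gamma2^j)$ in the last two.

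To the right of each dot stand two factors, each of the form $\phi(x)-\phi(y)$ with $\|\phi\|_\infty=O(2^{-j/2})$. Their product is a sum of four functions $\alpha(x)\beta(y)$ with $\|\alpha\|_\infty\|\beta\|_\infty=O(2^{-j})$. In the first two products one of the factors is $\bar b$, so \eqref{eq:tail} improves this bound to $O(\gamma^22^{-j})$. Hence \eqref{eq:D} is a sum of sixteen $O(\gamma)$-small terms.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

By \eqref{eq:cert} and Lemma~\ref{lem:merge} we have the exact identity
\begin{equation}\label{eq:final}
G=\sum_{j\notin J}(A_j+B_j)\;+\;\sum_{k\bmod r}|\Delta H_k|^4\;+\;\Bigl(\delta\sum_{f\in\cF}|\Delta f|^2+R\Bigr),
\end{equation}
where
\[
R=\sum_{j\in J}\bigl(A_j+B_j-|\Delta h_j|^4-D_j-\delta|\Delta v_j|^2\bigr).
\]
By Lemmas~\ref{lem:single} and~\ref{lem:merge} there is an absolute integer constant $C_0\ge2$ such that $R$ is a sum of at most $q=C_0L$ terms that are $C_0\gamma$-small over $\cF$. The family $\cF$ has at most $2L\le q$ members. Choose
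\[
r=\bigl\lceil4\log_2(48C_0^3L^3)\bigr\rceil .
\]
Then $C_0\gamma\le1/(48Lq^2)\le\delta/q^2$, so Proposition~\ref{prop:absorb} applies to the third summand of \eqref{eq:final}.

The first summand has $\rk\le48r$ by Proposition~\ref{prop:cert}. The matrix
\[
(\Delta H_k)^2=H_k(x)^2-2H_k(x)H_k(y)+H_k(y)^2
\]
has rank at most three, so the second summand has $\rk\le3r$. Altogether,
\[
\rk G\le51r+\sqrt q\,e^{O(\sqrt{\log q})}\le\sqrt L\,e^{O(\sqrt{\log(2L)})}.
\]
Lemma~\ref{lem:reduce} now gives the upper bound in Theorem~\ref{thm:main}. \qed

\section{Optimal equivariant psd lifts}\label{sec:equiv}

Let $\varphi=\pi/N$. In this section all functions are defined on the vertex angles $\theta$, which are the odd multiples of $\varphi$. For $K\subseteq\ZZ_N$ let $V_K$ be the span of the functions $e^{ik\theta}$, $k\in K$. It does not depend on the representatives chosen, and it has dimension $|K|$. Let $\Sigma_K$ be the cone of sums of functions $|h|^2$ with $h\in V_K$. Following \cite{FSP}, we call $K$ \emph{sos-valid} if $\cos\varphi-\cos\theta\in\Sigma_K$.

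We need two results from \cite{FSP}.
\begin{itemize}
\item[(F1)] (Theorem 10 and its proof.) Suppose $P_N$ has a rotation-equivariant Hermitian lift of size $d$, with representation $\varrho$. Then the set $K\subseteq\ZZ_N$ of characters occurring in $\varrho$ is sos-valid. Note that $|K|\le d$, and that $K=-K$ when $\varrho$ is real.
\item[(F2)] (Theorem 11.) Let $1\le s<N/2$. Suppose $K$ is partitioned into clusters, each contained in an arc $\{k,\dots,k+s\}$, and any two clusters are at cyclic distance greater than $s$. Then $K$ is not sos-valid.
\end{itemize}

Conversely, an sos-valid set $K$ gives a rotation-equivariant Hermitian lift of size $|K|$, by the moment construction of \cite{FSP,FSP2}. We recall why. Let $e(\theta)$ be the column vector formed by a basis of $V_K$, and let $\cL$ be the affine hull of the matrices $e(\theta)e(\theta)^*$. Since $V_K$ is invariant under rotations, every facet slack has the form $\Tr(Be(\theta)e(\theta)^*)$ with $B\succeq0$. The slacks span $1,\cos\theta,\sin\theta$, so some linear map $\pi$ sends $e(\theta)e(\theta)^*$ to $(\cos\theta,\sin\theta)$. For $Y\in\cL$ the corresponding slack of $\pi(Y)$ is $\Tr(BY)$, so the psd matrices in $\cL$ project onto $P_N$. The action on $V_K$ supplies $\varrho$.

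If $K=-K$, then $V_K$ is closed under conjugation and invariant under the dihedral group. Using a real basis and $|h|^2=(\Re h)^2+(\Im h)^2$, the same argument gives a real dihedral-equivariant lift of size $|K|$.

\subsection{Lower bounds}

Let $K$ be sos-valid. Its points cut the cycle $\ZZ_N$ into $m=|K|$ gaps, of lengths $d_1\le\dots\le d_m$. Put $S_i=d_1+\dots+d_i$, so that $S_m=N$. We claim that
\begin{equation}\label{eq:gaps}
d_1=1,\qquad d_{i+1}\le S_i\quad(1\le i<m).
\end{equation}
If $d_1\ge2$, apply (F2) to singleton clusters with $s=1$. If $d_{i+1}>S_i$, then $2S_i<S_{i+1}\le N$. Cut the cycle at the gaps numbered $i+1,\dots,m$. The resulting clusters lie in arcs of length at most $S_i$ and are at distance at least $d_{i+1}>S_i$ from one another, so (F2) applies with $s=S_i$. Either case contradicts the validity of $K$, which proves \eqref{eq:gaps}.

By \eqref{eq:gaps}, $N\le2^{m-1}$. Together with (F1), this gives the lower bound in Theorem~\ref{thm:equiv}(a).

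Now suppose $K=-K$. The reflection $k\mapsto-k$ fixes $f\le2$ gaps and groups the others into $p$ pairs of equal length, so $m=2p+f$. Order the gaps by length, keeping paired gaps adjacent. By \eqref{eq:gaps}, a fixed gap multiplies the partial sum by at most $2$ and a pair multiplies it by at most $3$. The list starts either with a fixed gap, of length $1$, or with a pair, of total length $2$. In both cases
\[
N\le\tfrac23\cdot3^p2^f=\tfrac23\,(2/\sqrt3)^f\,3^{m/2}\le3^{m/2}.
\]
This gives the lower bound in Theorem~\ref{thm:equiv}(b).

\subsection{Upper bounds}

For $0<a<N$ let $\sigma_a=\sin(a\varphi)>0$ and $\ell_a=(\cos a\varphi-\cos a\theta)/\sigma_a$. Say that $a$ is \emph{good} for $K$ if $a\ell_1-\ell_a\in\Sigma_K$. Clearly $1$ is good.

\begin{lem}\label{lem:good}
\begin{itemize}
\item[(i)] If $a,b$ are good, $a+b<N$, and $K$ contains a triple $(k-a,k,k+b)$, then $a+b$ is good.
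\item[(ii)] If $a$ and $N-a$ are good, then $K$ is sos-valid.
\end{itemize}
\end{lem}
\begin{proof}
We have the identity
\[
\ell_a+\ell_b-\ell_{a+b}=\frac{|\sigma_be^{-ia\theta}-\sigma_{a+b}+\sigma_ae^{ib\theta}|^2}{2\sigma_a\sigma_b\sigma_{a+b}},
\]
whose case $a=b$ is the doubling identity of \cite{FSP}. Indeed, the nonconstant terms on the two sides agree, and both sides vanish at $\theta=\varphi$. Multiplying by $e^{ik\theta}$ inside the modulus shows that the right side is in $\Sigma_K$, which proves (i).

For (ii), note that $\ell_{N-a}=-\ell_a$ on the vertex angles. Adding the two certificates gives $N\ell_1\in\Sigma_K$.
\end{proof}

\paragraph{The Hermitian case} Let $n=\lceil\log_2N\rceil$ and $k_j=\lceil N/2^{n-j}\rceil$, so that $1=k_0<k_1<\dots<k_n=N$. Take $K=\{0,k_0,\dots,k_{n-1}\}$.

We show by induction on $j\le n-1$ that all positive differences among $0,k_0,\dots,k_j$ are good. This is clear for $j=0$. Suppose it holds for $j$. The gap $k_{j+1}-k_j$ equals $k_j-0$ or $k_j-k_0$, so it is good. If $j+1<n$, then Lemma~\ref{lem:good}(i), applied to the triples $(k,k_j,k_{j+1})$ with $k\in K$ and $k<k_j$, completes the induction step.

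For $j=n-1$ we find that $k_{n-1}$ and $N-k_{n-1}$ are good. So $K$ is sos-valid, and $|K|=n+1$. This proves Theorem~\ref{thm:equiv}(a).

\paragraph{The real case} For a symmetric set $K$ containing $0$, Lemma~\ref{lem:good}(i) gives two rules.
\begin{itemize}
\item If $a$ is good, $3a<N$ and $a,3a\in K$, then $3a$ is good. Use the triples $(-a,0,a)$ and $(0,a,3a)$.
\item If $a,b$ are good, $a+b<N$ and $a,a+b\in K$, then $a+b$ is good. Use the triple $(0,a,a+b)$.
\end{itemize}
We apply them with Brauer's method for addition chains \cite{Brauer}. We may assume that $N$ is large. Let $w=\lceil\frac12\log_3\log N\rceil$ and $k=\lfloor N/2\rfloor$. Evaluate $k$ from its expansion in base $3^w$ by Horner's rule: start from the leading digit, and for each further digit triple $w$ times and then add that digit. This takes at most $(1+1/w)\log_3N$ steps.

Let $K$ consist of $0,1,\dots,3^w$, all the intermediate values including $k$, and the negatives of these numbers. By the second rule all nonzero digits are good. The two rules then show that every intermediate value is good, and in particular so is $k$. If $N$ is even, then $N-k=k$. If $N$ is odd, then $N-k=k+1\equiv-k$ lies in $K$, and it is good by the second rule. So $K$ is sos-valid, and
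\[
|K|\le1+2\cdot3^w+2(1+1/w)\log_3N=2\log_3N+O(\log N/\log\log N).
\]
This proves Theorem~\ref{thm:equiv}(b). \qed

\begin{rem}
If $N=2\cdot3^p$ or $N=4\cdot3^p$, the same argument shows that $N/2$ is good for $K=\{0,\pm1,\pm3,\dots,\pm3^p\}$. This set has $\lceil2\log_3N\rceil$ elements in $\ZZ_N$, so for these $N$ the lower bound in (b) is attained exactly.
\end{rem}

\section{Conclusion}

The smallest psd lifts of the regular $N$-gon have size $(\log N)^{1/2+o(1)}$, while its smallest LP lifts and its smallest equivariant psd lifts have size $\Theta(\log N)$. The value $1+\lceil\log_2N\rceil$ conjectured in \cite{VGG} is the correct one for equivariant Hermitian lifts. Together with \eqref{eq:FS}, Theorem~\ref{thm:main} also shows that the largest number of vertices of a polytope of psd rank at most $d$ is $2^{d^{2-o(1)}}$. The constants in our construction are large, and it says nothing new about small polygons.

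We have not proved that $\rankpsd(P_N)=\Theta(\sqrt{\log N})$. The remaining factor $e^{O(\sqrt{\log\log N})}$ comes entirely from Lemma~\ref{lem:behrend}, since the rest of the construction costs only $O(\log\log N)$. A better arrangement cannot remove this factor completely, because the graph removal lemma forces $m/\sqrt q\to\infty$ in Lemma~\ref{lem:behrend}. A bound of $O(\sqrt q)$ in Proposition~\ref{prop:absorb}, obtained by some other method, would settle the order of growth.

\end{document}
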